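\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\Gcal}{\mathcal G}
\newcommand{\sm}{\setminus}

\title{\scshape The average degree that forces highly connected subgraphs of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k$ and every $m\geq 2k$ we determine exactly which average degree forces a $(k+1)$-connected subgraph with more than $m$ vertices; in particular, we prove a conjecture of Carmesin. We also show for every $s\geq 1$ that average degree $2k-1+\sqrt{k^2+s^2-1}$ forces such a subgraph with more than $k+s$ vertices. For $s\leq k$, the amount by which this exceeds $3k-1$ is optimal up to a constant factor.
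\end{abstract}

\section{Introduction}

How large a highly connected subgraph does a graph of given density have to contain? For integers $m>k\geq 1$, let $d(k,m)$ be the supremum of the average degrees of the graphs\footnote{Graphs are finite and simple.} in which every $(k+1)$-connected subgraph has at most $m$ vertices.

Mader \cite{Mader72} showed in 1972 that $d(k,2k)\leq 4k$. Carmesin \cite{Carmesin} lowered the constant to the optimal value $\frac{10}{3}$. He also predicted the lower order terms \cite[Conjecture 7.4]{Carmesin}: for $n\geq k^2+k$, every $n$-vertex graph with more than
\begin{equation}\label{conj}
\left(\frac53k-\frac12-\frac1{6k}\right)(n-k)
\end{equation}
edges should contain a $(k+1)$-connected subgraph with more than $2k$ vertices. Krone \cite{Krone}, who reports that the argument in \cite{Carmesin} is incomplete, found a different proof. He showed for all $\sigma\geq\sqrt{2/3}$ that average degree $(2+\sigma+\frac1{3\sigma})k-1$ forces a $(k+1)$-connected subgraph with more than $(1+\sigma)k$ vertices. For $\sigma\geq1$ this is sharp up to an additive error of at most one.

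At the other end of the range lies Mader's conjecture \cite{Mader79} that large graphs without a $(k+1)$-connected subgraph have at most $\frac{3k-1}{2}(n-k)$ edges, so that $d(k,k+1)=3k-1$. Yuster \cite{Yuster} obtained the leading constant $\frac{193}{60}$ in place of $3$, and Bernshteyn and Kostochka \cite{BK} obtained $\frac{19}{6}$. Krone \cite{Krone} reached $3.109$, even for $\sigma=0.2$, and $3.16$ for $\sigma=0.527$.

\vspace{.3cm}

Our first result gives the exact value of $d(k,m)$ for all $m\geq 2k$. By $t_r(k)$ we denote the number of edges of the balanced complete $r$-partite graph on $k$ vertices.

\begin{thm}\label{exact}
Let $k\geq1$ and $m\geq 2k$ be integers, and let
\[
d=m+k-1+\frac1{m-k}\sum_{i\geq1}\frac{t_{2^i}(k)}{2^i}.
\]
An $n$-vertex graph has a $(k+1)$-connected subgraph with more than $m$ vertices if its average degree is at least $d$, or if $n\geq k(m-k)+k$ and it has more than $\frac d2(n-k)$ edges. In neither condition can $d$ be lowered; so $d(k,m)=d$.
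\end{thm}

The sum is at most $\frac{k^2-1}{3}$, with equality precisely when $k$ is a power of two, see Lemma~\ref{turan}. So the case $m=2k$ proves Carmesin's conjecture, and for every $k$ that is not a power of two it replaces \eqref{conj} by a smaller bound.

Our second result holds for every $m$.

\begin{thm}\label{general}
Let $k,s\geq1$ be integers, and let $\lambda=\sqrt{k^2+s^2-1}$. An $n$-vertex graph has a $(k+1)$-connected subgraph with more than $k+s$ vertices if its average degree is at least $2k-1+\lambda$, or if $n\geq k\lambda+k$ and it has more than $\frac12(2k-1+\lambda)(n-k)$ edges.
\end{thm}

For $s=\sigma k$ the leading constant is $2+\sqrt{1+\sigma^2}$. This improves the bounds of \cite{Krone} for all $\sigma<1/\sqrt2$; for instance, $3.109$ becomes $3.02$. For $s=1$ it is the bound conjectured by Mader. Theorem~\ref{general} shows that average degree $(3+\varepsilon)k$ forces a $(k+1)$-connected subgraph with more than $(1+\sqrt{2\varepsilon})k$ vertices. The square root is the true rate of growth:

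\begin{cor}\label{rate}
For all integers $1\leq s\leq k$,
\[
\frac{s^2-1}{12k}\leq d(k,k+s)-(3k-1)\leq\frac{s^2-1}{2k}.
\]
If $s\to\infty$ and $s/k\to0$, then $\frac1{12}$ can be replaced by $\frac38-o(1)$.
\end{cor}

As in the earlier work, we cut the graph repeatedly along separators, and the difficulty is to account for the edges inside these separators. For Theorem~\ref{exact} we follow the induction of Krone, which charges them to one of the two sides. We replace his quadratic estimates by integer `prices', which lose nothing to rounding.

For Theorem~\ref{general} we instead share each such edge between the two sides, in proportion to their sizes. The weights that accumulate in this way are recorded by placing the vertices in a Euclidean ball. Every step of the proof then comes down to the convexity of the squared norm. Both proofs are self-contained.

\section{Splits}\label{sec:splits}

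In this short section we collect the tools that are common to the later sections.

Throughout we fix $k,s\geq1$ and put $m=k+s$. Let $\Gcal$ be the class of graphs without a $(k+1)$-connected subgraph on more than $m$ vertices. It is closed under taking subgraphs. The \emph{excess} of a graph $G$ is $g(G)=|V(G)|-k$. We write $e(X)$ for the number of edges inside a vertex set $X$, and $x^+=\max\{x,0\}$.

A \emph{split} of $G$ is a partition $(A_1,S,A_2)$ of $V(G)$ with $|S|=k$ such that $A_1$ and $A_2$ are nonempty and not joined by an edge. Its \emph{sides} are the graphs $G_i=G[A_i\cup S]$. They satisfy
\[
g(G)=g(G_1)+g(G_2)\qquad\text{and}\qquad e(G)=e(G_1)+e(G_2)-e(S).
\]

\begin{lem}\label{split}
Every graph in $\Gcal$ of excess greater than $s$ has a split. If both sides of a split of a graph $G$ lie in $\Gcal$, then so does $G$.
\end{lem}

\begin{proof}
A graph as in the first claim has at least $k+2$ vertices and is not $(k+1)$-connected. So two of its vertices are separated by a set of at most $k$ other vertices, and we enlarge this set to size $k$ while avoiding those two. For the second claim, note that no $(k+1)$-connected subgraph meets both $A_1$ and $A_2$.
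\end{proof}

For real $L\geq1$ we define\footnote{The function $P$ plays the role of the term $\frac\gamma L-\epsilon$ in \cite{Carmesin}. A similar dyadic sum is used for hypergraphs by Ma, Xie and Zheng \cite{MXZ}.}
\[
T(L)=\sum_{j\geq1}(k-jL)^+\qquad\text{and}\qquad P(L)=\sum_{i\geq0}\frac{T(2^iL)}{2^{i+1}}.
\]
Both functions are convex and non-increasing, and they vanish for $L\geq k$. Moreover,
\begin{equation}\label{doubling}
P(2L)=2P(L)-T(L).
\end{equation}
If $L$ is an integer, then $T(L)$ counts the pairs in $\{1,\dots,k\}$ that are congruent modulo $L$. Hence $T(L)=\binom k2-t_L(k)$.

\begin{lem}\label{turan}
We have
\[
2\left(\binom k2-P(1)\right)=\sum_{i\geq1}\frac{t_{2^i}(k)}{2^i}\leq\frac{k^2-1}3,
\]
with equality if and only if $k$ is a power of two.
\end{lem}

\begin{proof}
The identity follows from $T(L)=\binom k2-t_L(k)$ and $t_1(k)=0$. Write $k=2^jx$ with $j$ an integer and $1\leq x<2$. We use $t_{2^i}(k)\leq(1-2^{-i})\frac{k^2}2$ for $i\leq j$, and $t_{2^i}(k)=\binom k2$ for $i>j$. So the sum is at most
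\[
\frac{k^2}{3}+\frac{x^2}6-\frac x2=\frac{k^2-1}3+\frac{(x-1)(x-2)}6.
\]
The last term is negative unless $x=1$, and for $x=1$ all estimates are tight.
\end{proof}

\section{Prices}\label{sec:prices}

In this section we prove the upper bounds of Theorem~\ref{exact}. So we assume that $s\geq k$. Let
\[
\alpha=\frac2s\left(\binom k2-P(1)\right)\qquad\text{and}\qquad
\beta=\frac1s\left(\binom m2-P(1)\right)=k+\frac{s-1+\alpha}2.
\]
By Lemma~\ref{turan} we have $2\beta=d$ and $0\leq\alpha<\frac k3\leq\frac s3$. By \eqref{doubling},
\begin{equation}\label{alpha}
\frac{s\alpha}2=\binom k2-P(1)=P(1)-P(2).
\end{equation}
We shall often meet the function
\begin{equation}\label{hdef}
h(a)=ka+\binom a2-\beta a=-\frac{sa}2-\frac{a(\alpha-a)}2=-\frac{s\alpha}2+\frac{(s-a)(\alpha-a)}2.
\end{equation}
In particular,
\begin{equation}\label{hbound}
h(a)\leq-\frac{sa}2\ \text{ for }0\leq a\leq\alpha,\qquad
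h(a)\leq-\frac{s\alpha}2\ \text{ for }\alpha\leq a\leq s.
\end{equation}

A \emph{price list} is a finite, possibly empty, list $N=(\nu_1,\dots,\nu_\ell)$ of integers between $0$ and $\frac{k-1}2$. We put $Q(N)=\sum_j\binom{\nu_j+1}2$ and
\[
F(G,N)=e(G)+\max\sum_{j}\bigl(\nu_j|X_j|-e(X_j)\bigr),
\]
where the maximum ranges over all pairwise disjoint, possibly empty, sets $X_1,\dots,X_\ell\subseteq V(G)$. For the empty list, $F(G,N)=e(G)$.

Let $G$ be a graph of excess $g\geq1$.
\begin{itemize}
\item It is \emph{tiny} if $g\leq\alpha$.
\item A \emph{core} of $G$ is a set $C$ of $k+c$ vertices, where $\alpha\leq c\leq s$, such that every vertex outside $C$ has at most $k$ neighbours in $C$. The graph $G$ is \emph{normal} if it has a core that misses at most $\alpha$ vertices.
\item It is \emph{rated} with a real number $L\geq\max\{2,\frac g{2s}\}$ if for every price list $N$,
\[
F(G,N)\leq\beta g+P(L)+L\cdot Q(N)-\frac12\left(\frac gs-L\right)^+.
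\]
\end{itemize}

\begin{prop}\label{types}
Every graph in $\Gcal$ of positive excess is tiny, normal or rated.
\end{prop}

The scheme of the proof is due to Krone \cite[Theorem 1a]{Krone}. This includes the families of disjoint sets, the idea of rating, the cores, and the partition in Case~5 below. The new ingredients are the prices, the exact function $P$, and the last term in the definition of `rated', which yields the conjectured range of $n$.

\begin{proof}[Proof that Proposition~\ref{types} implies the upper bounds of Theorem~\ref{exact}]
Let $G\in\Gcal$ have $n$ vertices and excess $g$. We may assume that $g\geq1$. If $G$ is tiny or normal, then $g\leq s+\alpha$, so $h(g)=\frac12g(g-s-\alpha)\leq0$. Hence $e(G)\leq\binom n2\leq\beta g+\binom k2$. If $G$ is rated, the empty price list gives the same bound. As $\beta\geq k$, it follows that $e(G)<\beta n$. So the average degree of $G$ is less than $d$.

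Now let $g\geq ks$. We have to show that $e(G)\leq\beta g$. For $k=1$ we have just done so. For $k\geq2$ we have $g>s+\alpha$, so $G$ is rated with some $L\geq\frac g{2s}\geq\frac k2$. Then $P(L)=\frac12(k-L)^+\leq\frac12(\frac gs-L)^+$, and the empty price list gives the claim.
\end{proof}

We prepare the proof of Proposition~\ref{types} with two lemmas. Where the price list is fixed, we write $F(G)$ and $Q$ for $F(G,N)$ and $Q(N)$. For every partition of $V(G)$ into sets $V_1,\dots,V_r$, the definition of $F$ gives
\begin{equation}\label{partition}
F(G)\leq\sum_iF(G[V_i])+\#\{\text{edges between different sets }V_i\}.
\end{equation}

\begin{lem}\label{clique}
For a graph $H$ with $a$ vertices,
\[
F(H)\leq\binom a2+\min\left\{Q,\frac{ka}2\right\}.
\]
If $a\leq s$, then also $F(H)\leq\frac as\left(\binom s2+Q\right)$.
\end{lem}

\begin{proof}
As the sets $X_j$ are disjoint, adding an edge does not decrease $F$. So we may assume that $H$ is complete. Then $F(H)=\binom a2+\sum_j(\nu_jx_j-\binom{x_j}2)$ for some integers $x_j\geq0$ with sum at most $a$. The first claim follows, because $\nu_j\leq\frac k2$ and because for all integers $\nu$ and $x$,
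\begin{equation}\label{integer}
\binom{\nu+1}2-\nu x+\binom x2=\frac{(\nu-x)(\nu-x+1)}2\geq0.
\end{equation}
For the second claim we show that for $0\leq x\leq a\leq s$,
\[
\nu x-\binom x2\leq\frac as\binom{\nu+1}2+\frac x2(s-a).
\]
The right hand side is affine in $a$. For $a=s$ the inequality is \eqref{integer}. For $a=x$ it is \eqref{integer} with $s$ in place of $x$, multiplied by $\frac xs$. Summing over $j$ yields $F(H)\leq\binom a2+\frac asQ+\frac a2(s-a)$, as desired.
\end{proof}

Suppose that $G$ has excess $g$ and a core of size $k+c$ that misses $r$ vertices. We apply \eqref{partition} and Lemma~\ref{clique} to the core and its complement. With \eqref{alpha} and \eqref{hbound} this gives
\begin{equation}\label{core}
F(G)\leq\beta g+\binom k2+h(c)+h(r)+2Q\leq\beta g+P(1)+h(r)+2Q.
\end{equation}

For a split $(A_1,S,A_2)$ of $G$ we write $g_i=|A_i|$. If the side $G_i$ is normal, we fix a core $C_i$ witnessing this and use the notation
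\[
R_i=V(G_i)\sm C_i,\quad c_i=|C_i|-k,\quad r_i=|R_i|,\quad x_i=|R_i\cap S|,\quad y_i=|R_i\sm S|.
\]
Then $g_i=c_i+r_i$, $|C_i\cap S|=k-x_i$ and $|C_i\sm S|=c_i+x_i$. If $k\leq3$, then $\alpha<1$ and so $r_i=0$. Let $\eta=0$ if $k\leq3$, and $\eta=\frac12$ otherwise.

\begin{lem}\label{attach}
If the side $G_1$ is normal, then
\[
F(G)\leq F(G_2)+\beta g_1+Q+P(3)-P(2)-\eta.
\]
\end{lem}

\begin{proof}
We drop the index $1$ from $C,R,c,r,x,y$, and apply \eqref{partition} to the sets $V(G_2)$, $C\sm S$ and $R\sm S$. An edge between two of them joins $C\sm S$ to $C\cap S$, or $R$ to $C$, or $R\sm S$ to $R\cap S$. So by Lemma~\ref{clique},
\begin{align*}
F(G)-F(G_2)&\leq\binom{c+x}2+Q+\binom y2+\frac{ky}2+(c+x)(k-x)+kr+xy\\
&=\beta g_1+Q+h(c)+h(r)+x(k-x)+\frac{ky}2\\
&\leq\beta g_1+Q+P(2)-P(1)+\frac{x(k-2x)}2.
\end{align*}
In the last step we used \eqref{alpha}, \eqref{hbound} and $s\geq k$. It remains to show that
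\[
x(k-2x)+2\eta\leq2\bigl(P(1)-2P(2)+P(3)\bigr).
\]
For $k\leq3$ the left hand side is zero, and we are done as $P$ is convex. Let $k\geq4$. As $2P-T$ is convex, the right hand side is at least
\[
T(1)-2T(2)+T(3)=2t_2(k)-t_3(k)\geq\frac{k^2-1}2-\frac{k^2}3>\frac{k^2}8\geq x(k-2x).
\]
The two ends of this chain are integers, so they differ by at least $1=2\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{types}]
We use induction on the excess $g$ of $G\in\Gcal$. If $g\leq s$, then $G$ is tiny or $V(G)$ is a core. So let $g>s$. By Lemma~\ref{split} there is a split $(A_1,S,A_2)$, and by induction each side is tiny, normal or rated. As $2\alpha<g$, they are not both tiny. Up to symmetry, five cases remain.

\medskip\noindent
\emph{Case 1: $G_1$ and $G_2$ are rated with $L_1\leq L_2$.}
Let $\nu=\lceil k/L_1\rceil-1$. As $L_1\geq2$, we have $0\leq\nu\leq\frac{k-1}2$. By the definition of $T$,
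\[
\nu k-L_1\binom{\nu+1}2=T(L_1).
\]
Let $N$ be a price list, and let $N'$ be obtained by appending $\nu$. Given disjoint sets $X_j$ in $G$, we use the sets $X_j\sm A_1$ in $G_2$. In $G_1$ we use the sets $X_j\cap A_1$ and, at price $\nu$, the set $S$. This shows that
\[
F(G,N)\leq F(G_1,N')-\nu k+F(G_2,N).
\]
Let $L=L_1+L_2$. As $x\mapsto x^+$ is subadditive, we obtain
\[
F(G,N)\leq\beta g+P(L_1)+P(L_2)-T(L_1)+L\cdot Q(N)-\frac12\left(\frac gs-L\right)^+.
\]
By \eqref{doubling} and convexity, $P(L_1)-T(L_1)=P(2L_1)-P(L_1)\leq P(L)-P(L_2)$. So $G$ is rated with $L$.

\medskip\noindent
\emph{Case 2: $G_1$ is tiny and $G_2$ is rated with $L_2$.}
By \eqref{partition} and the second part of Lemma~\ref{clique},
\[
F(G)\leq F(G_2)+kg_1+\frac{g_1}s\left(\binom s2+Q\right)=F(G_2)+\beta g_1-\frac{\alpha g_1}2+\frac{g_1}sQ.
\]
Let $L=L_2+\frac{g_1}s$. Convexity and \eqref{alpha} give $P(L_2)-P(L)\leq\frac{g_1}s(P(1)-P(2))=\frac{\alpha g_1}2$. Also $\frac gs-L=\frac{g_2}s-L_2$. So $G$ is rated with $L$.

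\medskip\noindent
\emph{Case 3: $G_1$ is normal and $G_2$ is rated with $L_2$.}
We have $P(3)-P(2)\leq P(L_2+1)-P(L_2)$ by convexity, and $\frac12(\frac{g_1}s-1)^+\leq\frac{r_1}{2s}\leq\eta$. So by Lemma~\ref{attach}, the graph $G$ is rated with $L_2+1$.

\medskip\noindent
\emph{Case 4: $G_1$ is tiny and $G_2$ is normal.}
A vertex of $A_1$ has at most $k$ neighbours in $G_2$. So $C_2$ is a core of $G$, and it misses $r\leq2\alpha\leq s$ vertices. If $r\leq\alpha$, then $G$ is normal. Otherwise $h(r)\leq P(2)-P(1)$. As $g\leq2s$, inequality \eqref{core} then shows that $G$ is rated with $2$.

\medskip\noindent
\emph{Case 5: $G_1$ and $G_2$ are normal.}
Here $g\leq2s+r_1+r_2\leq3s$.

First suppose that $r_i\geq1$ and $\alpha-r_i<\frac1s$ for some $i$, say for $i=2$. Then $\eta=\frac12$, and \eqref{hdef} gives $h(r_2)\leq P(2)-P(1)+\frac12$. We apply \eqref{core} to $G_2$ and insert the result into Lemma~\ref{attach}. This yields $F(G)\leq\beta g+P(3)+3Q$, so $G$ is rated with $3$.

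Hence we may assume that $r_i(\alpha-r_i)\geq\frac{r_i}s$ for both $i$, and by symmetry that $x_1\leq x_2$. We apply \eqref{partition} to the four sets
\[
C_2,\qquad(C_1\sm S)\cup(R_2\cap S),\qquad R_1\sm S,\qquad R_2\sm S.
\]
Of the edges between different sets, at most $y_1(k+x_1)$ meet $R_1\sm S$. Each of the others joins $C_1\sm S$ to $C_2\cap S$, or $R_2$ to $C_2$, or $R_2\sm S$ to $R_2\cap S$. So by Lemma~\ref{clique},
\begin{align*}
F(G)&\leq\binom{k+c_2}2+\binom{c_1+x_1+x_2}2+2Q+\binom{y_1}2+\binom{y_2}2+\frac k2(y_1+y_2)\\
&\qquad+y_1(k+x_1)+(c_1+x_1)(k-x_2)+kr_2+x_2y_2\\
&=\beta g+\binom k2+2Q+\sum_{i=1}^2\bigl(h(c_i)+h(r_i)\bigr)+c_1x_1+\frac k2(y_1+y_2).
\end{align*}
As $c_1,k\leq s$ and $x_1\leq x_2$, the last two terms sum to at most $\frac s2(r_1+r_2)$. By \eqref{alpha}, \eqref{hdef} and \eqref{hbound} we conclude that
\[
F(G)\leq\beta g+P(2)+2Q-\sum_{i=1}^2\frac{r_i(\alpha-r_i)}2\leq\beta g+P(2)+2Q-\frac{r_1+r_2}{2s}.
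\]
Since $(\frac gs-2)^+\leq\frac{r_1+r_2}s$, the graph $G$ is rated with $2$.
\end{proof}

\section{Sharing the separators}\label{sec:share}

In this section we prove Theorem~\ref{general}. Now $s\geq1$ is arbitrary. Let
\[
\lambda=\sqrt{k^2+s^2-1}\qquad\text{and}\qquad\delta=2k+\lambda+\frac1{2\lambda},
\]
and note that $\lambda\geq s$. As in \cite{Krone}, it is convenient to count ordered pairs and to add loops. So we let $E^*(H)$ be the set of ordered pairs $(v,w)$ of vertices of $H$ that are adjacent or equal.

A \emph{placement} $f$ of $H$ assigns to each vertex a vector of norm at most one with non-negative coordinates, all in the same Euclidean space. We write
\[
u_f(v,w)=\sqrt{1-\langle f(v),f(w)\rangle}\qquad\text{and}\qquad f(X)=\sum_{v\in X}f(v).
\]
One should think of $u_f(v,w)$ as an upper bound for the share of the edge $vw$ that is still charged to $H$. For a vertex set $S$ and a number $p$, let
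\[
W(H,S,p,f)=\sum_{(v,w)\in E^*(H)\sm S^2}u_f(v,w)+p\sum_{(v,w)\in E^*(H)\cap S^2}u_f(v,w).
\]

\begin{prop}\label{weighted}
Let $H\in\Gcal$, and let $V(H)$ be partitioned into a set $S$ of size $k$ and a set $A$ of size $a\geq1$. Let $\gamma\geq\max\{a,\lambda\}$ be real, and $p=a/\gamma$. Then every placement $f$ of $H$ satisfies
\begin{equation}\label{weq}
W(H,S,p,f)\leq\delta a+\frac{\lambda a}{2\gamma^2}\left(k^2-\left\|\frac{f(A)}p+f(S)\right\|^2\right).
\end{equation}
\end{prop}

\begin{proof}[Proof that Proposition~\ref{weighted} implies Theorem~\ref{general}]
Let $D=2k-1+\lambda$. For $a\leq k\lambda$ we apply the proposition with $f=0$ and $\gamma=k\lambda$. Then $pk=a/\lambda$, and \eqref{weq} reads
\[
2e(H)-2(1-p)e(S)+a+\frac a\lambda\leq\delta a+\frac a{2\lambda}.
\]
So for every $H\in\Gcal$ of excess $a\in[1,k\lambda]$ and every set $S$ of $k$ of its vertices,
\begin{equation}\label{rooted}
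2e(H)-2\left(1-\frac a{k\lambda}\right)e(S)\leq Da.
\end{equation}

We show by induction that $2e(G)\leq Dg$ for all $G\in\Gcal$ of excess $g\geq k\lambda$. For $g=k\lambda$ this is \eqref{rooted}. Otherwise $g>s$, so $G$ has a split $(A_1,S,A_2)$. Both its sides satisfy
\[
2e(G_i)-2\left(1-\frac{|A_i|}g\right)e(S)\leq D|A_i|.
\]
Indeed, this follows from \eqref{rooted} if $|A_i|\leq k\lambda$, and from the induction hypothesis otherwise. The sum of these two inequalities is $2e(G)\leq Dg$.

Together with \eqref{rooted}, this shows that every $G\in\Gcal$ with $n>k$ vertices satisfies $2e(G)\leq D(n-k)+k(k-1)<Dn$. Smaller graphs trivially have average degree less than $D$.
\end{proof}

The next lemma settles the start of the induction for Proposition~\ref{weighted}. Its proof replaces a graph by one of its sides, with the weights on that side scaled up so that the total vertex weight stays the same.

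\begin{lem}\label{small}
Let $H\in\Gcal$ have vertex set $V$ and excess $a\geq1$, and let $f$ be a placement of $H$. For all functions $\mu\colon V\to(0,\infty)$ and $\omega\colon V^2\to[1,\infty)$,
\begin{multline*}
2\sum_{(v,w)\in E^*(H)}\sqrt{\omega(v,w)\mu(v)\mu(w)}\;u_f(v,w)\\
\leq\omega(V^2)+\mu(V)^2-\Bigl\|\sum_{v\in V}\mu(v)f(v)\Bigr\|^2+s^2-a^2;
\end{multline*}
here $\mu$ and $\omega$ are extended to sets by summation.
\end{lem}

\begin{proof}
We use induction on $a$. Write $z=\sum_v\mu(v)f(v)$. First let $a\leq s$. Every pair satisfies
\[
2\sqrt{\omega(v,w)\mu(v)\mu(w)}\;u_f(v,w)\leq\omega(v,w)+\mu(v)\mu(w)u_f(v,w)^2.
\]
Summed over all of $V^2$, the right hand side gives $\omega(V^2)+\mu(V)^2-\|z\|^2$. The claim follows.

Now let $a>s$, and let $(A_1,S,A_2)$ be a split of $H$. Put $a_i=|A_i|$, $V_i=A_i\cup S$ and $\theta_i=\mu(A_i)/\mu(A_1\cup A_2)$; so $\theta_1+\theta_2=1$. We define $\mu_i$ on $V_i$ to be $\mu/\theta_i$ on $A_i$ and $\mu$ on $S$. We define $\omega_i$ on $V_i^2$ to be $\omega/\theta_i$ on the pairs with exactly one entry in $S$, and $\omega$ on all other pairs. We apply the induction hypothesis to $H[V_i]$, $\mu_i$ and $\omega_i$, multiply by $\theta_i$, and add the two inequalities.

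On the left hand side, $\theta_i\sqrt{\omega_i(v,w)\mu_i(v)\mu_i(w)}$ equals $\sqrt{\omega(v,w)\mu(v)\mu(w)}$ for pairs outside $S^2$, and it equals $\theta_i$ times this number for pairs in $S^2$. So we obtain exactly the left hand side of the lemma.

On the right hand side, $\mu_i(V_i)=\mu(V)$. The vectors $z_i=\sum_{v\in V_i}\mu_i(v)f(v)$ satisfy $\theta_1z_1+\theta_2z_2=z$, and so $\theta_1\|z_1\|^2+\theta_2\|z_2\|^2\geq\|z\|^2$. Finally, as $\omega\geq1$,
\begin{align*}
\sum_{i=1}^2\theta_i\bigl(\omega_i(V_i^2)-a_i^2\bigr)
&=\omega(V^2)-\omega(A_1\times A_2)-\omega(A_2\times A_1)\\
&\qquad-\sum_{i=1}^2\bigl((1-\theta_i)\,\omega(A_i^2)+\theta_ia_i^2\bigr)\\
&\leq\omega(V^2)-2a_1a_2-a_1^2-a_2^2=\omega(V^2)-a^2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{weighted}]
We use induction on $a$. Write $z=f(A)/p+f(S)$.

First we reduce to the case that $\gamma$ equals $\gamma'=\max\{a,\lambda\}$. Let $\tau=\gamma'/\gamma\leq1$ and $p'=a/\gamma'=p/\tau$. We define a placement $f'$ with one more coordinate by
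\[
f'(v)=(f(v),0)\ \text{ for }v\in A,\qquad f'(v)=\bigl(\tau f(v),\sqrt{1-\tau^2}\bigr)\ \text{ for }v\in S.
\]
On $S^2$ we have $u_{f'}=\tau u_f$. On all other pairs $u_{f'}\geq u_f$, since the inner products are non-negative. Hence $W(H,S,p,f)\leq W(H,S,p',f')$. The vector $z'=f'(A)/p'+f'(S)$ equals $(\tau z,k\sqrt{1-\tau^2})$, so
\[
\frac{k^2-\|z'\|^2}{\gamma'^2}=\frac{k^2-\|z\|^2}{\gamma^2}.
\]
Thus \eqref{weq} for $\gamma'$ and $f'$ implies \eqref{weq} for $\gamma$ and $f$. From now on we assume that $\gamma=\max\{a,\lambda\}$.

Suppose that $a\leq\lambda$, so that $\gamma=\lambda$ and $p=a/\lambda$. Let $\mu$ be $1/p$ on $A$ and $1$ on $S$. Let $\omega$ be $1/p$ on the pairs with exactly one entry in $S$, and $1$ on all other pairs. Lemma~\ref{small} gives
\begin{align*}
\frac2p\,W(H,S,p,f)&\leq(a^2+2k\lambda+k^2)+(\lambda+k)^2-\|z\|^2+s^2-a^2\\
&=2\lambda\delta+k^2-\|z\|^2,
\end{align*}
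where we used $k^2+s^2=\lambda^2+1$. Multiplying by $\frac p2$ yields \eqref{weq}.

Now suppose that $a>\lambda$, so that $\gamma=a$, $p=1$ and $z=f(V(H))$. As $a>s$, there is a split $(A_1,S',A_2)$ of $H$; let $H_1$ and $H_2$ be its sides. Put $p_i=|A_i|/a$ and $z_i=f(A_i)/p_i+f(S')$. The induction hypothesis, applied to both sides with the same $\gamma$, gives
\[
W(H,S,1,f)=\sum_{i=1}^2W(H_i,S',p_i,f)\leq\delta a+\frac\lambda{2a}\sum_{i=1}^2p_i\bigl(k^2-\|z_i\|^2\bigr).
\]
As $p_1+p_2=1$ and $p_1z_1+p_2z_2=z$, the last sum is at most $k^2-\|z\|^2$. This is \eqref{weq}.
\end{proof}

\section{Extremal constructions}\label{sec:extremal}

In this section we show that Theorem~\ref{exact} is sharp and prove Corollary~\ref{rate}. Both rely on the doubling construction of Carmesin \cite[Examples 7.1 and 7.3]{Carmesin}, which we state for an arbitrary starting graph and arbitrary $k$.

Let $K(n,L)$ be the graph on $\{1,\dots,n\}$ in which distinct numbers are adjacent if they are congruent modulo $L$. It is the disjoint union of $L$ cliques, possibly empty, whose sizes differ by at most one.

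\begin{lem}\label{double}
If $H\in\Gcal$ has an induced copy of $K(2k,L)$, then there are arbitrarily large graphs $G\in\Gcal$ with
\[
\frac{e(G)}{g(G)}=\frac{e(H)-P(L)}{g(H)}.
\]
In particular, $d(k,m)$ is at least twice this number.
\end{lem}

\begin{proof}
Let $S$ be the set $\{1,\dots,k\}$ in the copy of $K(2k,L)$. It spans $T(L)$ edges. If $L\geq k$, then $S$ is independent and $P(L)=0$. In this case we glue any number of copies of $H$ along $S$; the result lies in $\Gcal$ by Lemma~\ref{split}.

Otherwise we glue two copies of $H$ along $S$ to obtain $H'\in\Gcal$. The two copies of $\{k+1,\dots,2k\}$ together induce a copy of $K(2k,2L)$ in $H'$. We have $g(H')=2g(H)$, and $e(H')-P(2L)=2(e(H)-P(L))$ by \eqref{doubling}. So we may replace $(H,L)$ by $(H',2L)$, and repeat this until $L\geq k$.
\end{proof}

\begin{eg}
For $m\geq2k$, let $H$ be the complete graph on $m$ vertices and $L=1$. The ratio in Lemma~\ref{double} is $\frac1s(\binom m2-P(1))=\frac d2$. So the edge bound of Theorem~\ref{exact} is attained for infinitely many $n$, and the proof of that theorem is complete.
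\end{eg}

\begin{eg}\label{second}
Let $s\leq k$, $q=\lceil k/s\rceil$, and let $\ell\geq2$ be an integer. We obtain $H$ by joining a copy $X$ of $K(k,q)$ completely to $\ell$ disjoint cliques $Y_1,\dots,Y_\ell$ of size $k$. For $s=1$ this is Mader's construction \cite{Mader79}.

The graph $H[X\cup Y_i]$ arises by gluing complete graphs of order at most $m$ along $Y_i$, and $H$ arises by gluing these graphs along $X$. So $H\in\Gcal$. The union of the $Y_i$ contains an induced $K(2k,\ell)$. As $g(H)=\ell k$ and $e(H)=\frac{3k-1}2\ell k+T(q)$, Lemma~\ref{double} gives
\begin{equation}\label{lower}
d(k,k+s)\geq3k-1+\frac{2\,(T(q)-P(\ell))}{\ell k}.
\end{equation}
\end{eg}

\begin{proof}[Proof of Corollary~\ref{rate}]
The upper bound follows from Theorem~\ref{general}, as $\lambda\leq k+\frac{s^2-1}{2k}$.

The summands in the definition of $T$ are non-increasing in $j$. Hence $T(2L)\leq\frac12T(L)$ and, by comparison with an integral, $T(L)\leq\frac{k^2}{2L}$. So $P(L)\leq\frac23T(L)\leq\frac{k^2}{3L}$. Let $q=\lceil k/s\rceil$ and $\rho=k/q$. From $t_q(k)\leq(1-\frac1q)\frac{k^2}2$ we get $T(q)\geq\frac k2(\rho-1)$.

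For $\ell=2q$ we have $P(\ell)\leq\frac13T(q)$, so the last term of \eqref{lower} is at least $\frac{\rho(\rho-1)}{3k}$. Moreover $\rho\geq\frac{s+1}2$: this is clear for $q=1$, and for $q\geq2$ it follows from $k\geq(q-1)s+1$. This gives the lower bound $\frac{s^2-1}{12k}$.

For general $\ell$ the same estimates give
\begin{equation}\label{asym}
d(k,k+s)\geq3k-1+\left(\frac1{q\ell}-\frac2{3\ell^2}\right)k-\frac1\ell.
\end{equation}
If $s\to\infty$ and $s/k\to0$, then $q=(1+o(1))k/s$. For $\ell=\lceil4q/3\rceil$ the last two terms then sum to $(\frac38-o(1))\frac{s^2}k$.
\end{proof}

\section{Concluding remarks}

We have not determined $d(k,m)$ for $k+2\leq m<2k$. For $s=\sigma k$ with $1/\sqrt2\leq\sigma<1$ we do not improve the leading constants of \cite{Krone}. For small $\sigma$ the remaining gap is narrow. For example, for $\sigma=\frac15$ and large $k$, Theorem~\ref{general} and \eqref{asym} with $\ell=7$ place $d(k,k+s)/k$ between $3.0149$ and $3.0199$.

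The leading constants at $\sigma=0$ and $\sigma=1$ might suggest the formula $3+\frac{\sigma^2}3$ for the range in between. This is false: by \eqref{asym} the constant is at least $3+\frac5{54}$ for $\sigma=\frac12$, and at least $3+\frac38\sigma^2$ whenever $1/\sigma$ is a multiple of three.

\begin{que}
Does $\frac k{s^2}\bigl(d(k,k+s)-(3k-1)\bigr)$ converge as $s\to\infty$ and $s/k\to0$? If so, where in the interval $[\frac38,\frac12]$ is its limit?
\end{que}

\end{document}
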